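# A power saving in the uniform Wilton bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda(n)$ be the Hecke eigenvalues of a holomorphic or Maass cusp form for $SL_2(\mathbb Z)$ with analytic conductor $\asymp T^2$. We prove that $\sum_{n\le N}\lambda(n)e(n\alpha)\ll N^{1/2}T^{\theta}\log 2N$, uniformly in $\alpha$, $N$ and the form, with an exponent $\theta<5/12$. The previous exponent, due to Godber, was $1/2+\varepsilon$.

## 1. Introduction

Let $f$ be a cuspidal Hecke eigenform for $\Gamma=SL_2(\mathbb Z)$ with normalized eigenvalues $\lambda(n)$.

- If $f$ is holomorphic of weight $k$, put $\kappa=1$ and $T^2=\frac k2(\frac k2-1)$.
- If $f$ is a Maass form, put $\kappa=-1$ and let $T^2$ be its Laplace eigenvalue.

In both cases $T>1$ and the analytic conductor is $\asymp T^2$. We study
$$S(N,\alpha)=\sum_{n\le N}\lambda(n)e(n\alpha),\qquad e(x)=e^{2\pi ix}.$$

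**Previous results.** Wilton's classical bound [W] is $S(N,\alpha)\ll_f N^{1/2}\log 2N$. For fixed $f$ the logarithm was removed by Jutila [J] in the holomorphic case and by Jääsaari and Vesalainen [JV] in the Maass case. For varying $f$, Godber [G, Theorems 1.1 and 1.2] proved
$$S(N,\alpha)\ll_\varepsilon N^{1/2+\varepsilon}T^{1/2+\varepsilon}.\tag{1.1}$$
Templier observed (see [G]) that the holomorphic case also follows from Xia's sup-norm bound. To my knowledge, (1.1) is the best known dependence on $f$ that is uniform in $N$ and $\alpha$.

The bound (1.1) is trivial for $N\le T$. Its exponent $1/2$ is a convexity barrier, because an exponent $\theta$ implies $L(\frac12,f)\ll T^{\theta+\varepsilon}$ on taking $\alpha=0$.

**Theorem.** *For every $f$ as above, every $N\ge1$ and every real $\alpha$,*
$$S(N,\alpha)\ll N^{1/2}\,T^{5/12-10^{-9}}\log 2N,$$
*with an absolute implied constant.*

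In particular, $S(N,\alpha)\ll N^{1-10^{-9}}$ as soon as $N\ge T^{5/6}$. By orthogonality, the same bounds hold for sums over any arithmetic progression.

**Method and credit.** Sections 2–4 prove the exponent $5/12+\varepsilon$. We express the sum through geodesic integrals of a microlocalized vector, in the spirit of Nelson–Venkatesh [NV] and Assing–Toma [AT]. We then apply the amplifier of Iwaniec and Sarnak [IS]. The resulting saving $T^{1/12}$ equals the saving in [IS] for sup-norms, and that of Marshall [M, Theorem 1.2(a)] for geodesic periods on compact arithmetic surfaces.

Those arguments bound the off-diagonal terms in absolute value. Section 5 passes $5/12$ by proving cancellation among these terms. We cover the matrices of square determinant by linear families, and show that the exponential sums attached to most pairs of families are nearly orthogonal. The constant $10^{-9}$ is not optimized.

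Throughout, $\varepsilon>0$ is arbitrarily small and may change from line to line. We fix a sufficiently small absolute constant $c_0>0$ and put
$$\delta=T^{-1/2}.$$

## 2. Reduction to a geodesic integral

Let $G=SL_2(\mathbb R)$ and
$$\mathbf e=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad \mathbf f=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad \mathbf h=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad \mathbf p=\mathbf e+\kappa\mathbf f,\quad \mathbf z=\mathbf e-\kappa\mathbf f.$$
Write $\mathsf n(x)=\exp(x\mathbf e)$, $\mathsf a(t)=\exp(t\mathbf h)$ and $\mathsf k(\theta)=\exp(\theta(\mathbf e-\mathbf f))$. For $h=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in G$, let $\|h\|$ be the operator norm and put $d(h)=|B|+|C|$. We have
$$h\mathbf eh^{-1}=\begin{pmatrix}-AC&A^2\\-C^2&AC\end{pmatrix},\qquad h\mathbf fh^{-1}=\begin{pmatrix}BD&-B^2\\D^2&-BD\end{pmatrix}.\tag{2.1}$$
We also use the elementary estimate
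$$\operatorname{meas}\{|t|\le1:\ |ae^t+be^{-t}|\le\rho\}\ll\frac{\rho}{|a|+|b|}\qquad(a,b\in\mathbb R),\tag{2.2}$$
which follows on multiplying by $e^t$ or by $e^{-t}$.

Let $\pi$ be the representation of $PGL_2(\mathbb R)$ generated by $f$. It acts by right translation on functions on $PGL_2(\mathbb Z)\backslash PGL_2(\mathbb R)=\Gamma\backslash G$. We need the following standard facts about its Kirillov model; see [BH, §2.1].

Each smooth vector $\phi$ has an expansion
$$\phi(\mathsf n(x)\mathsf a(t))=\sum_{n\ne0}\frac{\lambda(|n|)}{|n|^{1/2}}W_\phi(2\pi ne^t)e(nx).\tag{2.3}$$
Every function in $C_c^\infty(\mathbb R^\times)$ occurs as some $W_\phi$. Moreover,
$$\|\phi\|_2^2=C_\pi\int_{\mathbb R^\times}|W_\phi(y)|^2\frac{dy}{|y|},\qquad C_\pi\ll T^\varepsilon,\qquad \sum_{n\le x}|\lambda(n)|^2\ll x(xT)^\varepsilon.\tag{2.4}$$
In particular, the $L^2(dy/|y|)$ norm of $W_\phi$ is $G$-invariant.

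On $W_\phi$, the element $\mathbf e$ acts by $iy$ and $\mathbf h$ acts by $y\partial_y$. The Casimir element $\mathbf h^2-\mathbf h+\mathbf{ef}$ acts by $\kappa T^2$. In the coordinate $y=Te^{\delta r}$ we therefore have
$$\mathbf e=iTe^{\delta r},\qquad \mathbf h=\delta^{-1}\partial_r,\qquad \mathbf f=-ie^{-\delta r}(\kappa T-\partial_r^2+\delta\partial_r).\tag{2.5}$$

Call $\phi$ a *packet* if $W_\phi$ vanishes for $y<0$ and $W_\phi(Te^{\delta r})=\delta^{-1/2}b(r)$, where $b$ is smooth, supported in $[-1,1]$, and satisfies $b^{(j)}\ll_j1$. A packet has $\|W_\phi\|_2\ll1$ and $\|\phi\|_2\ll T^\varepsilon$.

Define a linear form $\xi$ on the Lie algebra by $\xi(\mathbf e)=1$, $\xi(\mathbf h)=0$, $\xi(\mathbf f)=-\kappa$. Put $\nabla_X=\delta(X-iT\xi(X))$. Note that $\nabla_{\mathbf p}=\delta\mathbf p$.

**Lemma 1.** *The operator $\mathbf z-2iT$, and the operators $\nabla_X$ for bounded $X$, map packets to packets.*

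*Proof.* By (2.5),
$$\mathbf z-2iT=2iT(\cosh\delta r-1)-i\kappa e^{-\delta r}(\partial_r^2-\delta\partial_r).$$
Since $T=\delta^{-2}$, the coefficients of this operator are bounded on $[-1,1]$, together with each of their derivatives. By (2.5) the same holds for $\nabla_{\mathbf e},\nabla_{\mathbf h},\nabla_{\mathbf f}$. ∎

Fix $b\ge0$ with $\int b=1$, and let $\phi$ be the corresponding packet. Fix a real $w\in C_c^\infty(-c_0,c_0)$ with $\int w(t)e^{t/2}dt=1$. Put
$$P(g)=\int w(t)\phi(g\mathsf a(t))\,dt.$$

**Lemma 2.** $S(N,\alpha)\ll N^{1/2}T^{1/4}(\log2N)\sup_g|P(g)|$.

*Proof.* Put $u_0=\log(T/2\pi N)-2$ and insert (2.3) into
$$\int_{u_0}^\infty P(\mathsf n(\alpha)\mathsf a(u))e^{-u/2}du.$$
The $n$th term is supported on $|u-\log(T/2\pi n)|\le2$. Its integral over all of $\mathbb R$ is $b_0(2\pi\delta/T)^{1/2}\lambda(n)e(n\alpha)$, where $b_0=\int b(r)e^{-\delta r/2}dr\asymp1$.

Hence there are weights $\varrho_n$, independent of $\alpha$, with $\varrho_n=1$ for $n\le N$ and $\varrho_n=0$ for $n>e^4N$, such that
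$$\widetilde S(\alpha):=\sum_{n\ge1}\varrho_n\lambda(n)e(n\alpha)\ll(T/\delta)^{1/2}e^{-u_0/2}\sup|P|\ll N^{1/2}T^{1/4}\sup|P|.$$
Finally, $S(N,\alpha)=\int_0^1\widetilde S(\alpha+\beta)\sum_{n\le N}e(-n\beta)\,d\beta$, and the inner sum has $L^1$ norm $O(\log2N)$. ∎

It remains to prove
$$P(g)\ll T^{1/6-10^{-9}}.\tag{2.6}$$
Since $P$ is left $\Gamma$-invariant, we may assume that
$$g=\mathsf n(x_0)\mathsf a(\log Y)\mathsf k(\theta),\qquad |x_0|\le\tfrac12,\quad Y\ge\tfrac{\sqrt3}2.$$

## 3. The bound high in the cusp

**Lemma 3.** $P(g)\ll T^\varepsilon(1+T^{1/4}Y^{-1/2})$.

*Proof.* For $|t|\le c_0$ put $h_t=\mathsf k(\theta)\mathsf a(t)$ and $W_t=W_{\pi(h_t)\phi}$. Let $X=h_t^{-1}\mathbf eh_t$ and $X'=h_t^{-1}\mathbf hh_t$. By (2.1),
$$\xi_t:=\xi(X)=e^{-t}\cos^2\theta+\kappa e^t\sin^2\theta.$$

The function $U(y)=(1+\delta^2(y-T\xi_t)^2)W_t(y)$ corresponds to the vector $\pi(h_t)(1-\nabla_X^2)\phi$. The function $\delta(y\partial_y-iT\xi(X'))U$ corresponds to $\pi(h_t)\nabla_{X'}(1-\nabla_X^2)\phi$. Both functions have norm $O(1)$ by Lemma 1.

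Apply the inequality $\|F\|_\infty^2\le2\|F\|_2\|F'\|_2$ to $F(u)=e^{-iT\xi(X')u}U(\pm e^u)$. This gives
$$W_t(y)\ll\delta^{-1/2}\psi(y/T-\xi_t),\qquad \psi(u)=(1+u^2/\delta^2)^{-1}.$$
By (2.3),
$$P(g)\ll\delta^{-1/2}\sum_{n\ne0}\frac{|\lambda(|n|)|}{|n|^{1/2}}\mu_n,\qquad \mu_n=\int_{-c_0}^{c_0}\psi(2\pi nY/T-\xi_t)\,dt.\tag{3.1}$$

Since $\psi(u-a)\psi(u-b)\ll\psi(a-b)\bigl(\psi(u-a)+\psi(u-b)\bigr)$, we have
$$\sum_n\mu_n^2\ll(1+\delta T/Y)\iint\psi(\xi_t-\xi_{t'})\,dt\,dt'.$$
Now $\xi_t-\xi_{t'}=2\sinh(\frac{t-t'}2)\,\dot\xi_{(t+t')/2}$, where the dot denotes the derivative. By (2.2), the double integral is
$$\ll\int_{-1}^1\min(1,\delta/|\dot\xi_u|)\,du\ll\delta T^\varepsilon.$$
Thus $\sum\mu_n^2\ll T^\varepsilon(\delta+1/Y)$.

For $|n|>T^2$ we have $\mu_n\ll T/n^2$, so these terms contribute $O(1)$ to (3.1). For the remaining terms, apply Cauchy–Schwarz and (2.4). ∎

Lemma 3 proves (2.6) when $T$ is bounded or $Y\ge T^{1/4}$. **From now on, $T$ is large and $Y\le T^{1/4}$.**

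## 4. Amplification

### 4.1. Thickening the geodesic

Near the identity of $G$, use the coordinates
$$x(t,r,s)=\exp(t\mathbf h)\exp(r\mathbf p)\exp(s\mathbf z).$$
By bi-invariance, Haar measure has the form $J(r)\,dt\,dr\,ds$, with $J$ smooth and positive.

Choose a real $\chi\in C_c^\infty(-c_0,c_0)$ equal to $1$ near $0$, and put $\omega_1(s)=\max(s,0)\chi(s)$. Integration by parts gives
$$F(0)=\int(\omega_0F+\omega_1F'')$$
for all smooth $F$, with a fixed $\omega_0\in C_c^\infty(-c_0,c_0)$.

Apply this identity first to functions $r\mapsto\phi(y\exp(\delta r\mathbf p))$. For each resulting vector $\phi'$, apply it again to $s\mapsto e^{-2iTs}\phi'(y\exp(s\mathbf z))$. By Lemma 1, $P(g)$ is a sum of four expressions
$$\delta^{-1}\int_G\phi^*(gx)\overline{\Psi(x)}\,dx,\qquad \Psi(x(t,r,s))=\omega(t,r/\delta,s)e^{2iTs}.\tag{4.1}$$
Here $\phi^*$ is a packet, and $\Psi$ vanishes outside the coordinate patch. The function $\omega$ is real and supported in $[-c_0,c_0]^3$, with supremum and Lipschitz constant $O(1)$. We fix the expression of largest modulus.

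Put $\Pi(y)=\sum_{\gamma\in\Gamma}\Psi(g^{-1}\gamma y)$, so that (4.1) equals $\delta^{-1}\langle\phi^*,\Pi\rangle$. Let $\mathcal T_n$ be the normalized, self-adjoint Hecke operators on $L^2(\Gamma\backslash G)$. They satisfy $\mathcal T_n\phi^*=\lambda(n)\phi^*$. Unfolding gives
$$K(n):=\langle\mathcal T_n\Pi,\Pi\rangle=n^{-1/2}\sum_{\substack{\gamma\in M_2(\mathbb Z)\\ \det\gamma=n}}\mathcal K(\tilde\gamma),$$
where
$$\tilde\gamma=\frac{g^{-1}\gamma g}{\sqrt{\det\gamma}},\qquad \mathcal K(h)=\int_G\Psi(hx)\overline{\Psi(x)}\,dx.$$

If $x=x(t,r,s)$ lies in the support of $\Psi$, then $x\mathbf zx^{-1}=e^t\mathbf e-\kappa e^{-t}\mathbf f+O(\delta)$. If $hx$ also lies in the support, then $hx\mathbf zx^{-1}h^{-1}$ has diagonal entries $O(\delta)$. By (2.1), in that case
$$h=I+O(c_0),\qquad ACe^t+\kappa BDe^{-t}\ll\delta.\tag{4.2}$$
Together with (2.2), this gives
$$\mathcal K(h)\ll\frac{\delta^2}{\delta+d(h)}.\tag{4.3}$$

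### 4.2. Counting matrices

**Lemma 4.** *Let $M\ge1$ and $0<\eta\le1$, and put $\mathcal B=M+\eta M^2Y+\eta^2M^3$. The number of $\gamma\in M_2(\mathbb Z)$ with*
$$M^2\le\det\gamma\le16M^2,\qquad \|\tilde\gamma\|\ll1,\qquad d(\tilde\gamma)\ll\eta$$
*is $O(M\mathcal B)$. The number of these with square determinant is $O(M^\varepsilon\mathcal B)$.*

*Proof.* Write $\gamma^0=2\gamma-(\operatorname{tr}\gamma)I=\begin{pmatrix}a&b\\c&-a\end{pmatrix}$. Then $g^{-1}\gamma^0g=\sigma\operatorname{diag}(1,-1)+O(\eta M)$ with $\sigma\ll M$. Conjugating by the bounded matrix $\mathsf n(x_0/Y)\mathsf k(\theta)$ gives
$$(a,\ b/Y,\ cY)=\sigma(a_*,b_*,c_*)+O(\eta M).$$
Here $(a_*,b_*,c_*)$ is bounded, depends only on $g$, and satisfies $a_*^2+b_*c_*=1$. So $|a_*|\gg1$ or $|c_*|\gg1$.

In the first case, $a$ determines $\sigma$ up to $O(\eta M)$. In the second case, $c$ does. The number of possible $\gamma^0$ is accordingly
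$$\ll M(1+\eta MY)(1+\eta M/Y)\quad\text{or}\quad\ll(1+M/Y)(1+\eta M)(1+\eta MY).$$
Both are $O(\mathcal B)$. Since $\operatorname{tr}\gamma\ll M$, the first claim follows.

If $\det\gamma=m^2$, then $(\operatorname{tr}\gamma-2m)(\operatorname{tr}\gamma+2m)=a^2+bc$. When the right side is nonzero, $\gamma^0$ leaves $O(M^\varepsilon)$ choices for the trace.

Otherwise $\gamma^0$ is nilpotent. This forces $\sigma\ll\eta M$, and hence $a,\ b/Y,\ cY\ll\eta M$. There are $O(1+\eta MY)$ such $\gamma^0$ with $a=0$. By the divisor bound, there are $O(\eta M^{1+\varepsilon})$ with $a\neq0$. Multiplying by the $O(M)$ possible traces gives $O(M^\varepsilon\mathcal B)$. ∎

Split $\delta+d(\tilde\gamma)$ dyadically and use (4.3). For $1\le M\le T$ we obtain
$$\sum_{M^2\le n\le16M^2}|K(n)|\ll T^\varepsilon M(\delta+\delta^2MY+\delta^2M^2),\tag{4.4}$$
$$\sum_{M\le m\le4M}\frac1m\sum_{\substack{\det\gamma=m^2\\ d(\tilde\gamma)\le2\eta}}|\mathcal K(\tilde\gamma)|\ll T^\varepsilon(\delta+\delta^2MY+\eta\delta^2M^2)\qquad(\delta\le\eta\le1).\tag{4.5}$$
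For $\eta=1$, the left side of (4.5) dominates $\sum_{M\le m\le4M}|K(m^2)|$.

### 4.3. The amplifier

Let $2\le L\le T^{1/4}$. Since $\lambda(p)^2-\lambda(p^2)=1$, there is $j\in\{1,2\}$ such that $|\lambda(p^j)|\ge\frac12$ for $\gg L/\log L$ primes $p\in[L,2L]$. Let $\mathcal A=\sum_p\operatorname{sgn}(\lambda(p^j))\mathcal T_{p^j}$, summed over these primes. By self-adjointness and Cauchy–Schwarz,
$$|P(g)|^2\ll T^{1+\varepsilon}L^{-2}\langle\mathcal A^2\Pi,\Pi\rangle.$$

Expand $\mathcal A^2$ using $\mathcal T_m\mathcal T_n=\sum_{d\mid(m,n)}\mathcal T_{mn/d^2}$. The contributions are as follows.

- The operator $\mathcal T_1$ occurs $O(L)$ times. By (4.4) with $M=1$, it contributes $O(T^\varepsilon\delta L)$.
- Each $\mathcal T_n$ with $L^2\le n\le4L^2$ occurs $O(1)$ times. By (4.4) with $M=L$, these contribute $O(T^\varepsilon\delta L)$.
- If $j=2$, there remain the operators $\mathcal T_{m^2}$ with $m\in\mathcal M$. Here $\mathcal M$ is the set of products of two distinct primes in $[L,2L]$.

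Therefore
$$|P(g)|^2\ll T^{1+\varepsilon}L^{-2}\Bigl(\delta L+\sum_{m\in\mathcal M}|K(m^2)|\Bigr).\tag{4.6}$$

Taking $L=T^{1/6}$ and using (4.5) with $M=L^2$, $\eta=1$ gives $P(g)\ll T^{1/6+\varepsilon}$. This already proves the Theorem with exponent $5/12+\varepsilon$.

## 5. Cancellation in the off-diagonal terms

From now on put
$$\tau=2\cdot10^{-8},\qquad L=T^{1/(6-4\tau)},\qquad M=L^2,\qquad \eta=M^{-\tau}.$$
Then $T=M^{3-2\tau}$, $Y\le M^{3/4}$ and $\mathcal M\subset[M,4M]$.

**Proposition 5.** $\displaystyle\sum_{m\in\mathcal M}|K(m^2)|\ll\delta^2M^{2-\tau+\varepsilon}$.

Granting this, (4.6) gives
$$|P(g)|^2\ll T^\varepsilon\bigl(T^{1/2}L^{-1}+L^{2-2\tau}\bigr)\ll T^{1/2+\varepsilon}L^{-1}.$$
Since $1/(12-8\tau)>1/12+\tau/18>1/12+10^{-9}$, we obtain (2.6) and hence the Theorem.

To prove the proposition, fix a Lipschitz function $\chi_1$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
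$$F(h)=\delta^{-2}\mathcal K(h)\chi_1(d(h)/\eta).$$
By (4.3), $F\ll M^\tau$. By (4.5), the difference $\mathcal K-\delta^2F$ makes an acceptable contribution. It therefore suffices to show that
$$\sum_{m\in\mathcal M}\Bigl|\sum_{\det\gamma=m^2}F(\tilde\gamma)\Bigr|\ll M^{3-\tau+\varepsilon}.\tag{5.1}$$

### 5.1. The phase of the kernel

Let $(\sin_\kappa,\cos_\kappa)$ mean $(\sin,\cos)$ if $\kappa=1$, and $(\sinh,\cosh)$ if $\kappa=-1$. For $h$ near $I$, define the small real number $\vartheta(h)$ by
$$\sin_\kappa\vartheta=\operatorname{sgn}(B)\sqrt{|BC|}.$$

**Lemma 6.** *Suppose $F(h_0)\ne0$. On the set of $h\in G$ with $\|h-h_0\|\le c_0\eta$ we have*
$$h=I+O(c_0),\qquad C=-\kappa B(1+O(c_0)),\qquad |B|\gg\eta.\tag{5.2}$$
*On this set, $e^{-2iT\vartheta(h)}F(h)$ has Lipschitz constant $O(\eta^{-4})$.*

*Proof.* The relations (5.2) follow from (4.2), because $d(h_0)\ge\eta$ and $\delta=o(\eta)$.

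Define $t_0,t_1$ by $e^{t_1-t_0}=A/D$ and $e^{t_1+t_0}=-\kappa B/C$. Matrix multiplication shows that
$$h=\mathsf a(t_1)\exp(\vartheta\mathbf z)\mathsf a(-t_0).$$
The functions $t_0,t_1,\vartheta$ of $h$ are $O(c_0)$ and have Lipschitz constant $O(1/\eta)$. Also
$$ACe^t+\kappa BDe^{-t}=-2\kappa\sin_\kappa\vartheta\,\cos_\kappa\vartheta\,\sinh(t-t_0).$$
By (4.2), the integral defining $\mathcal K(h)$ may therefore be restricted to $t=t_0+u$ with $u\ll\delta/\eta$.

Define smooth functions $f_j(\vartheta,u,r)$ by
$$\exp(\vartheta\mathbf z)\,x(u,r,0)\exp(-\vartheta\mathbf z)=x(f_1,f_2,f_3).$$
All three vanish at $u=r=0$. Since $[\mathbf z,\mathbf h]=-\mathbf p$ and $[\mathbf z,\mathbf p]=4\kappa\mathbf h$, the conjugation preserves the span of $\mathbf h$ and $\mathbf p$. So $f_3$ vanishes to second order at $u=r=0$, for every $\vartheta$. In the range of integration it follows that
$$\partial_\vartheta f_1,\ \partial_\vartheta f_2\ll\delta/\eta,\qquad \partial_\vartheta f_3\ll\delta^2/\eta^2.$$

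Now $hx(t_0+u,r,s)=x(t_1+f_1,f_2,s+\vartheta+f_3)$. Hence
$$e^{-2iT\vartheta}\mathcal K(h)=\iiint\omega(t_1+f_1,f_2/\delta,s+\vartheta+f_3)\,\omega(t_0+u,r/\delta,s)\,e^{2iTf_3}J(r)\,du\,dr\,ds.$$
The integral is over a box of volume $O(\delta^2/\eta)$ that does not depend on $h$. The integrand has Lipschitz constant $O(\eta^{-2})$ in $(t_0,t_1,\vartheta)$. So the left side has Lipschitz constant $O(\delta^2\eta^{-4})$ in $h$. The cutoff $\chi_1$ adds only $O(\eta^{-2})$ to the Lipschitz constant of $e^{-2iT\vartheta}F$. ∎

### 5.2. Covering the matrices by linear families

For $v\in\mathbb Z^2$, let $|v|$ be the Euclidean length of $g^{-1}v$. Then $|v|\gg Y^{-1/2}$ for $v\ne0$. We use two standard facts about a planar lattice of covolume $V$.

- **(a)** It has $O(1+\rho^2/V)$ primitive vectors of length at most $\rho$.
- **(b)** If its nonzero vectors have length at least $\rho_0$, then a convex region in a disc of radius $\rho$ contains $\text{area}/V+O(1+\rho/\rho_0)$ lattice points.

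For each primitive $v\in\mathbb Z^2$, fix $\sigma_v\in\Gamma$ with first column $v$. Put
$$\mathcal G_m=\{\gamma\in M_2(\mathbb Z):\det\gamma=m^2,\ \|\tilde\gamma\|\le2\}.$$
For $\gamma\in\mathcal G_m$ we have $|v|/2\le|\gamma v|/m\le2|v|$.

**Lemma 7.** *Let $\rho,\rho'\ge1$. The number of $\gamma\in\mathcal G_m$ such that $\gamma v\in\mathbb Zv'$ for some primitive $v,v'$ with $|v|\le\rho$ and $|v'|\le\rho'$ is*
$$\ll m^\varepsilon\bigl(\rho^2\rho'^2+m(Y^{1/2}+\rho)(Y^{1/2}+\rho')\bigr).$$

*Proof.* Such a matrix has the form
$$\gamma=\sigma_{v'}\begin{pmatrix}a&j\\0&m^2/a\end{pmatrix}\sigma_v^{-1},\qquad a\mid m^2,\quad j\in\mathbb Z.\tag{5.3}$$
Increasing $j$ by one adds to $\tilde\gamma$ a fixed matrix of norm $|v||v'|/m$. So there are $O(1+m/(|v||v'|))$ choices of $j$.

By (a), there are $O(\rho^2)$ vectors $v$, and dyadic summation gives $\sum_v|v|^{-1}\ll Y^{1/2}+\rho$. The same holds for $v'$ with $\rho'$. Summing over $a,v,v'$ proves the lemma. ∎

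Let $\Lambda_\gamma=\{v\in\mathbb Z^2:\gamma v\equiv0\pmod m\}$. By the Smith normal form, it has index $m/c$ in $\mathbb Z^2$, where $c\mid m$ is the gcd of the entries of $\gamma$. By Minkowski's theorem it contains a nonzero vector of length $O(m^{1/2})$. Lemma 7 then gives, for all $m\geq1$,
$$\#\mathcal G_m\ll m^\varepsilon(m^2+mY).\tag{5.4}$$

Put $R=M^{1/2+3\tau}$ and $\Omega=[1,2]\times[0,\frac12]$. A *chart* is a pair $(v,v')$ of primitive vectors with
$$g^{-1}v\in R\Omega,\qquad R/2\le|v'|\le5R.$$
There are $O(R^4)$ charts. For $\gamma\in\mathcal G_m$, let $\mathcal N(\gamma)$ be the number of charts with $\gamma v=mv'$. Put
$$\mathcal N_m=\frac{R^2}{2\zeta(2)m},$$
so that $\mathcal N_m\asymp M^{6\tau}$ for $m\in\mathcal M$.

**Lemma 8.** *For $m\in\mathcal M$,*
$$\sum_{\gamma\in\mathcal G_m}\bigl|1-\mathcal N(\gamma)/\mathcal N_m\bigr|\ll M^{2-2\tau+\varepsilon}.$$

*Proof.* By (a) applied to $\Lambda_\gamma$, we have $\mathcal N(\gamma)\ll c\,\mathcal N_m$. If $c>1$ then $c\ge L$. By (5.4), the matrices with $c>1$ therefore contribute
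$$\ll\sum_{c\mid m,\ c>1}c\,\#\mathcal G_{m/c}\ll M^\varepsilon(M^2/L+MY),$$
which is acceptable.

Now let $c=1$ and put $\rho_0=M^{1/2-\tau}$. Call $\gamma$ exceptional if one of the following holds.

1. $\Lambda_\gamma$ contains a nonzero vector of length at most $\rho_0$.
2. $\Lambda_\gamma$ contains a nonzero $v$ with $|v|\le3R$ such that $v$ or $\gamma v/m$ is divisible by a prime factor of $m$.

Apply Lemma 7 to the underlying primitive vectors. With $\rho=\rho'=2\rho_0$, it gives $O(M^{2-2\tau+\varepsilon})$ matrices of the first kind. With $\{\rho,\rho'\}=\{6R,6R/L\}$, it gives $O(M^{15/8+3\tau+\varepsilon})$ of the second kind. Each exceptional matrix contributes $O(1)$.

Suppose $\gamma$ is not exceptional. Let $v$ be primitive in $\Lambda_\gamma$ with $g^{-1}v\in R\Omega$, and put $v'=\gamma v/m$. No prime factor of $m$ divides $v$ or $v'$. A prime $p\nmid m$ cannot divide $v$, since then $v/p\in\Lambda_\gamma$. It cannot divide $v'$ either, since $\operatorname{adj}(\gamma)v'=mv$. So $(v,v')$ is a chart.

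Thus $\mathcal N(\gamma)$ is exactly the number of primitive points of $g^{-1}\Lambda_\gamma$ in $R\Omega$. By Möbius inversion and (b),
$$\mathcal N(\gamma)=\sum_{d\le3R/\rho_0}\mu(d)\Bigl(\frac{R^2}{2md^2}+O\Bigl(\frac R{d\rho_0}\Bigr)\Bigr)=\mathcal N_m\bigl(1+O(M^{-2\tau}\log M)\bigr).$$
Summing with (5.4) completes the proof. ∎

For a chart $\mathfrak c=(v,v')$ put
$$h_{\mathfrak c}(\beta)=g^{-1}\sigma_{v'}\mathsf n(\beta)\sigma_v^{-1}g.$$
The condition $\gamma v=mv'$ means that $a=m$ in (5.3). Lemma 8 and the bound $F\ll M^\tau$ give, for $m\in\mathcal M$,
$$\sum_{\det\gamma=m^2}F(\tilde\gamma)=\frac1{\mathcal N_m}\sum_{\mathfrak c}\sum_{j\in\mathbb Z}F(h_{\mathfrak c}(j/m))+O(M^{2-\tau+\varepsilon}).\tag{5.5}$$

### 5.3. Reduction to pure exponential sums

The matrix $h_{\mathfrak c}(\beta)$ is affine in $\beta$, and its slope has norm $|v||v'|\asymp R^2$. Partition $\mathbb R$ into half-open intervals $I$ of length
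$$\Delta=R^{-2}M^{-5\tau}=M^{-1-11\tau}.$$
Call $\nu=(\mathfrak c,I)$ a *piece* if $F\circ h_{\mathfrak c}$ is not identically zero on $I$. Each chart has $O(M^{5\tau})$ pieces. So the number of pieces is $O(\mathcal J)$, where
$$\mathcal J=R^4M^{5\tau}=M^{2+17\tau}.$$

For a piece $\nu$, write $I_\nu$ for its interval and $\beta_\nu$ for the left endpoint. Put $\Theta_\nu(\beta)=T\vartheta(h_{\mathfrak c}(\beta))/\pi$. On $I_\nu$ the matrix $h_{\mathfrak c}$ moves by $O(\eta^5)$. Lemma 6 therefore gives a constant $z_\nu\ll M^\tau$ such that
$$F(h_{\mathfrak c}(\beta))=z_\nu e(\Theta_\nu(\beta))+O(M^{-\tau})\qquad(\beta\in I_\nu).$$

For $m\in\mathcal M$, the number of pairs $(\nu,j)$ with $j/m\in I_\nu$ is at most $\sum_{\gamma\in\mathcal G_m}\mathcal N(\gamma)\ll\mathcal N_mM^{2+\varepsilon}$. So (5.5) becomes
$$\sum_{\det\gamma=m^2}F(\tilde\gamma)=\frac1{\mathcal N_m}\sum_\nu z_\nu E_\nu(m)+O(M^{2-\tau+\varepsilon}),\tag{5.6}$$
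where
$$E_\nu(m)=\sum_{j:\ j/m\in I_\nu}e(\Theta_\nu(j/m)).$$
We use this definition for all integers $m\in[M,4M]$. The sum has at most one term, because $4M\Delta<1$.

**Lemma 9.** *(i) On $I_\nu$ we have*
$$\Delta|\Theta_\nu'|\asymp M^{3-7\tau},\qquad \Delta^l\Theta_\nu^{(l)}\ll_lM^{3-11\tau}\quad(l\ge2).$$

*(ii) An arc of $\mathbb R/\mathbb Z$ of length $\ell\ge R^{-2}$ contains $\beta_\nu$ for $O(\mathcal JY\ell)$ pieces $\nu$.*

*Proof.* (i) Write $g^{-1}v=(v_1,v_2)^{\mathsf T}$. By (2.1),
$$h_{\mathfrak c}'=h_{\mathfrak c}\begin{pmatrix}-v_1v_2&v_1^2\\-v_2^2&v_1v_2\end{pmatrix},\qquad\text{so}\qquad (BC)'=ACv_1^2-BDv_2^2.$$
We have $v_1\asymp R$ and $v_2^2\le v_1^2/4$. By (5.2), $|(BC)'|\asymp|B|R^2$. Hence $|(\vartheta\circ h_{\mathfrak c})'|\asymp R^2$.

Again by (5.2), the derivatives of $\vartheta$ of order $l$ in $(B,C)$ are $O_l(\eta^{1-l})$. Hence $(\vartheta\circ h_{\mathfrak c})^{(l)}\ll_l\eta^{1-l}R^{2l}$. Both claims follow from $R^2\Delta=\eta^5$ and $T=M^{3-2\tau}$.

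(ii) It suffices to treat $\ell=R^{-2}$. Fix a real $\beta$ representing a point of the arc, and fix $v$ in one of $O(R^2)$ ways.

If $\beta_\nu=\beta+n+O(R^{-2})$ with $n\in\mathbb Z$, then $\sigma=\sigma_{v'}\mathsf n(n)\in\Gamma$ satisfies $g^{-1}\sigma\mathsf n(\beta)\sigma_v^{-1}g=O(1)$. Any two such elements satisfy $g^{-1}\sigma_1\sigma_2^{-1}g=O(1)$. By Lemma 4, with both of its parameters equal to $1$, there are $O(Y)$ of them. Since $\sigma$ determines $v'$, we obtain $O(R^2YM^{5\tau})$ pieces. ∎

### 5.4. Near-orthogonality

We use the following derivative test of Heath-Brown [HB, Theorem 1]. Let $n\ge3$ and put $\varsigma=1/(n(n-1))$. If $\Phi$ is smooth and real, with $|\Phi^{(n)}|\asymp\Lambda$ on an interval of length $X\ge1$, then the sum over the integers of that interval satisfies
$$\sum_se(\Phi(s))\ll_{n,\varepsilon}X^{1+\varepsilon}\bigl(\Lambda^{\varsigma}+X^{-\varsigma}+X^{-2\varsigma}\Lambda^{-2\varsigma/n}\bigr).\tag{5.7}$$

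**Lemma 10.**
$$\sum_{\nu_1,\nu_2}\Bigl|\sum_{M\le m\le4M}E_{\nu_1}(m)\overline{E_{\nu_2}(m)}\Bigr|\ll\mathcal J^2M^{1-10^{-6}}.$$

*Proof.* Put $H=M^{1/40}$ and $Q=M/H$. Write $\beta_i,I_i,\Theta_i$ for the data of $\nu_i$.

*Step 1: resonant pairs.* Call $(\nu_1,\nu_2)$ resonant if
$$\|l_1\beta_1+l_2\beta_2\|_{\mathbb R/\mathbb Z}\le H^3/Q$$
for some $(l_1,l_2)\in\mathbb Z^2\setminus\{0\}$ with $|l_1|,|l_2|\le H^2$.

Fix $(l_1,l_2)$, say with $l_1\ne0$, and fix $\nu_2$. Then $\beta_1$ lies in one of $|l_1|$ arcs, each of length $2H^4/(M|l_1|)\ge R^{-2}$. By Lemma 9(ii), the total number of resonant pairs is
$$\ll H^4\cdot\mathcal J\cdot\mathcal JYH^4/M\le\mathcal J^2M^{-1/20}.$$
Each contributes $O(M)$, which is acceptable. From now on we consider a pair that is not resonant.

*Step 2: a common denominator.* Let $C_1$ be a large absolute constant and put $\rho=Q\Delta=H^{-1}M^{-11\tau}$. We claim that there are integers $q\in(Q,2Q]$ and $a_1,a_2$ with
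$$|q\beta_1-a_1-C_1\rho|\le\rho,\qquad |q\beta_2-a_2|\le\rho.\tag{5.8}$$

Take a fixed nonzero smooth function $\ge0$ supported in $[-1,1]^2$. Dilate it by $\rho$, translate it by $(C_1\rho,0)$, and periodize it to obtain a function $V$ on $\mathbb R^2/\mathbb Z^2$. Then $\hat V(0)\asymp\rho^2$ and $\sum_l|\hat V(l)|\ll1$. The frequencies with $\max|l_i|>H^2$ have total mass $O(M^{-10})$.

Summing geometric series and using non-resonance, we get
$$\sum_{Q<q\le2Q}V(q\beta_1,q\beta_2)=\hat V(0)Q+O(Q/H^3).$$
This is positive, because $\rho^2H^3=HM^{-22\tau}\to\infty$. This proves (5.8).

It follows from (5.8) that
$$\tfrac12(C_1-1)\Delta\le\beta-\frac{a_1}q\le(C_1+2)\Delta\quad(\beta\in I_1),\qquad \Bigl|\beta-\frac{a_2}q\Bigr|\le2\Delta\quad(\beta\in I_2).\tag{5.9}$$

*Step 3: progressions modulo $q$.* Fix a residue class and write $m=m_0+qs$. Let $b_i$ be an absolutely least residue of $-a_im_0$ modulo $q$.

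If $j/m\in I_i$, then (5.9) gives $qj-a_im\ll qM\Delta=o(q)$, so $qj-a_im=b_i$. Conversely, $(a_im+b_i)/q$ is an integer for every $m$ in the class. So this class contributes exactly $\sum_se(\Phi(s))$, where
$$\Phi(s)=\Theta_1\Bigl(\frac{a_1}q+y_1(s)\Bigr)-\Theta_2\Bigl(\frac{a_2}q+y_2(s)\Bigr),\qquad y_i(s)=\frac{b_i}{q(m_0+qs)}.$$
The conditions on $s$ are $M\le m_0+qs\le4M$ and $a_i/q+y_i(s)\in I_i$ for $i=1,2$. By monotonicity they define a real interval, of length at most $3H$.

On this interval, $y_i^{(l)}=l!\,(-q/m)^ly_i$, where $m=m_0+qs$, and $y_i\ll\Delta$. The chain rule and Lemma 9(i) give, for each fixed $n\geq1$,
$$\Phi^{(n)}(s)=n!\,(-q/m)^n\bigl(\Theta_1'y_1-\Theta_2'y_2+O_{n,C_1}(M^{3-11\tau})\bigr).$$
By (5.9) and Lemma 9(i), if $C_1$ is large enough then
$$|\Theta_1'y_1-\Theta_2'y_2|\asymp M^{3-7\tau}.$$

Take $n=121$. Since $q/m\asymp1/H$ and $M^3=H^{120}$, we obtain
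$$|\Phi^{(121)}|\asymp\Lambda:=H^{-1}M^{-7\tau}\in[H^{-2},H^{-1}].$$
The right side of (5.7) increases with $X$. Hence $\sum_se(\Phi(s))\ll H^{1-1/14520+\varepsilon}$. This bound is trivial if the interval has length less than $1$.

Summing over the $q\le2M/H$ residue classes gives
$$\sum_{M\le m\le4M}E_{\nu_1}(m)\overline{E_{\nu_2}(m)}\ll M^{1-1/580800+\varepsilon}\ll M^{1-10^{-6}}$$
for each of the $O(\mathcal J^2)$ non-resonant pairs. ∎

### 5.5. Conclusion

Apply Cauchy–Schwarz in $m$, extend the sum by positivity to all integers in $[M,4M]$, and use Lemma 10. This gives
$$\sum_{m\in\mathcal M}\frac1{\mathcal N_m}\Bigl|\sum_\nu z_\nu E_\nu(m)\Bigr|\ll M^{-6\tau}M^{1/2}\bigl(M^{2\tau}\mathcal J^2M^{1-10^{-6}}\bigr)^{1/2}=M^{3+12\tau-5\cdot10^{-7}}.$$
Since $13\tau<5\cdot10^{-7}$, the right side is at most $M^{3-\tau}$. Together with (5.6), this proves (5.1). Proposition 5 follows, and with it the Theorem. ∎

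## References

[AT] E. Assing and R. Toma, *The orbit method in number theory through the sup-norm problem for GL(2)*, arXiv:2503.06224.

[BH] V. Blomer and G. Harcos, *The spectral decomposition of shifted convolution sums*, Duke Math. J. 144 (2008); arXiv:math/0703246.

[G] D. Godber, *Additive twists of Fourier coefficients of modular forms*, J. Number Theory 133 (2013); arXiv:1203.4526.

[HB] D. R. Heath-Brown, *A new $k$th derivative estimate for exponential sums via Vinogradov's mean value*, Proc. Steklov Inst. Math. 296 (2017).

[IS] H. Iwaniec and P. Sarnak, *$L^\infty$ norms of eigenfunctions of arithmetic surfaces*, Ann. of Math. 141 (1995).

[J] M. Jutila, *On exponential sums involving the Ramanujan function*, Proc. Indian Acad. Sci. Math. Sci. 97 (1987).

[JV] J. Jääsaari and E. V. Vesalainen, *Exponential sums related to Maass forms*, arXiv:1409.7235.

[M] S. Marshall, *Geodesic restrictions of arithmetic eigenfunctions*, Duke Math. J. 165 (2016); arXiv:1204.0781.

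[NV] P. D. Nelson and A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021); arXiv:1805.07750.

[W] J. R. Wilton, *A note on Ramanujan's arithmetical function $\tau(n)$*, Proc. Cambridge Philos. Soc. 25 (1929).
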